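\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\allowdisplaybreaks

\begin{document}

\title[The $C^{p'}$-regularity conjecture in three dimensions]{The $C^{p'}$-regularity conjecture in three dimensions for $2<p\le4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak solutions of the $p$-Poisson equation
\[
 -\Delta_pu=f\quad\text{in }B_1\subset\R^3,
\]
where $f\in L^\infty(B_1)$, and prove that
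\[
 2<p\le4\quad\Longrightarrow\quad u\in C^{1,\frac1{p-1}}_{\mathrm{loc}}(B_1).
\]
The exponent is optimal, so this settles the three-dimensional $C^{p'}$-regularity conjecture in the stated range. Earlier results outside the plane require $p$ to be sufficiently close to $2$ or sufficiently large, or restrict the class of solutions. We also show that, for a $p$-harmonic function of three variables, the flux $|Du|^{p-2}Du$ is of class $C^{1,\gamma}$ if $2<p\le4$, and $u$ is of class $C^{2,\gamma}$ if $\frac43\le p<2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal gradient regularity for the $p$-Poisson equation
\begin{equation}\label{eq:main}
 -\Delta_pu:=-\dv\bigl(|Du|^{p-2}Du\bigr)=f\quad\text{in }B_1\subset\R^n,
\end{equation}
where $1<p<\infty$ and $f\in L^\infty(B_1)$. Our results are for $n=3$.

Solutions of \eqref{eq:main} are locally of class $C^{1,\alpha_0}$ for some small $\alpha_0(n,p)>0$; see the classical works \cite{Ura68,Uhl77,DiB83,Lew83,Tol84}. Put $p':=\frac p{p-1}$. The function $|x|^{p'}$ has constant $p$-Laplacian, so for $p>2$ the exponent cannot exceed $p'-1=\frac1{p-1}$. The \emph{$C^{p'}$-regularity conjecture} asserts that, for $p>2$, every solution of \eqref{eq:main} belongs to $C^{1,\frac1{p-1}}_{\mathrm{loc}}$.

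For $n=2$, the conjecture was proved by Ara\'ujo--Teixeira--Urbano~\cite{ATU17}. The same authors showed in \cite{ATU18} that, in any dimension, it follows from a $C^{1,\alpha}$-estimate for $p$-harmonic functions with $\alpha>\frac1{p-1}$, and they treated several special classes of solutions. In the plane, the complex gradient of a $p$-harmonic function is quasiregular, and the required exponent comes from the work of Iwaniec--Manfredi~\cite{IM89} and Baernstein--Kovalev~\cite{BK05}. These complex methods are not available for $n\ge3$.

Recent progress in higher dimensions concerns the two ends of the range of $p$. Pimentel--Rampasso--Santos~\cite{PRS20} obtained any prescribed exponent below $1$ for $p$ close to $2$. Lee--Lee~\cite{LL26} then proved the conjecture for $2<p<2+\varepsilon_n$ with some $\varepsilon_n>0$, and the sharp exponent of $p$-harmonic functions near $p=2$ was identified in \cite{Sharp26}. Ma--Wang--Zhu~\cite{MWZ26a} proved the conjecture for all sufficiently large $p$. In \cite{MWZ26b} they showed that it is equivalent to the homogeneous estimate above and that the set of $p$ for which it holds is open. In a different direction, Oh~\cite{Oh26} covered all $p>2$ for axially symmetric solutions. As far as we know, the conjecture for general solutions has remained open even for $n=p=3$.

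A related problem is the differentiability of the nonlinear fields attached to a $p$-harmonic function. Balci--Diening--Weimar~\cite{BDW20} conjectured that the \emph{natural gradient}
\begin{equation}\label{eq:V}
 V:=|Du|^{\frac{p-2}2}Du
\end{equation}
is of class $C^1$. This would give $|Du|^{p-2}Du\in C^1$ for $p\ge2$ and $Du\in C^1$ for $p\le2$. Kauranen--Siltakoski~\cite{KS26} disproved the assertion about $V$ for $n\ge3$ and $p<2$ close to $2$. This does not decide the two weaker assertions, which for $n\ge3$ have been studied near $p=2$ in \cite{Sharp26}.

Our starting point is the scheme by which Wang~\cite{Wan26} proved almost Lipschitz gradient estimates for degenerate or singular parabolic equations close to the heat equation. A solution is compared with a model solution that has better decay. The comparison is repeated as long as the slope at the center is small relative to the scale. At the first scale where this fails, the equation is nondegenerate. For \eqref{eq:main}, this separation into critical and noncritical regimes goes back to \cite{Tei14,ATU17}. The exponent that it produces is limited by the decay of the model, which suggests the following question:

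\vspace{2mm}

\textit{``Can the decay needed in the critical regime be proved for a fixed $p$ away from $2$, without complex analysis?''}

\vspace{2mm}

Harmonic approximation does not answer it, since there is no small parameter. We use instead that $V$ is at an explicit distance from the gradients of harmonic functions, in the sense that its divergence and curl are bounded by a null Lagrangian. Combining this bound with the Pohozaev identity, we obtain a positive answer in $\R^3$ for $\frac43\le p\le4$.

\begin{theorem}\label{thm:main}
Let $n=3$ and $f\in L^\infty(B_1)$, and let $u$ be a bounded weak solution of \eqref{eq:main}. Assume that either
\begin{enumerate}[label=\rm(\roman*)]
\item $2<p\le4$ and $\beta=\frac1{p-1}$, or
\item $\frac43\le p<2$ and $0<\beta<1$.
\end{enumerate}
Then $u\in C^{1,\beta}(B_{\frac12})$ and
\[
 \|Du\|_{C^{0,\beta}(B_{1/2})}\le C\Bigl(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Bigr),
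\]
where $C$ depends only on $p$ and $\beta$.
\end{theorem}

\begin{theorem}\label{thm:homogeneous}
Let $n=3$, $\frac43\le p\le4$ and $p\ne2$, and set $m:=\max\{1,p-1\}$. There exist $\gamma\in(0,1)$ and $C$, depending only on $p$, such that every bounded $p$-harmonic function $u$ in $B_1$ satisfies
\[
 \bigl\||Du|^{m-1}Du\bigr\|_{C^{1,\gamma}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}^m .
\]
Thus $|Du|^{p-2}Du\in C^{1,\gamma}_{\mathrm{loc}}$ if $2<p\le4$, and $u\in C^{2,\gamma}_{\mathrm{loc}}$ if $\frac43\le p<2$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main}(i) includes the conformally invariant case $p=n=3$. Unlike \cite{LL26,MWZ26a,Oh26}, it assumes neither an asymptotic regime nor a symmetry. It is not a proof of the whole conjecture: we make no claim for $p>4$ or for $n\ge4$. The dimension determines the constants in Lemmas~\ref{lem:pointwise} and \ref{lem:symbol}, and the range of $p$ comes from Lemma~\ref{lem:algebra}.
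\end{remark}

Lee--Lian--Yun--Zhang~\cite{LLYZ25} proved that solutions of $u_t=\Delta_pu$ with $p>2$ have a locally bounded time derivative, which reduces their spatial regularity to the elliptic problem. Theorem~\ref{thm:main} therefore has the following consequence.

\begin{corollary}[Parabolic case]
Let $n=3$ and $2<p\le4$, and let $u$ be a continuous weak solution of $u_t=\Delta_pu$ in $B_1\times(-1,0)$. Then $u(\cdot,t)$ is bounded in $C^{1,\frac1{p-1}}(B_{\frac12})$, locally uniformly in $t$. The exponent is optimal.
\end{corollary}

\begin{proof}
Fix a compact interval $I\subset(-1,0)$. By \cite{LLYZ25}, $u_t\in L^\infty(B_{3/4}\times I)$. For almost every $t\in I$, the function $u(\cdot,t)$ solves \eqref{eq:main} in $B_{3/4}$ with $f=-u_t(\cdot,t)$. Theorem~\ref{thm:main}, with scaling and covering, gives a bound independent of such $t$. Continuity of $u$ extends it to every $t\in I$. The solution $|x|^{p'}+3(p')^{p-1}t$ shows optimality.
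\end{proof}

\subsection{Outline of the proof}

The critical/noncritical scheme is taken from the works cited above. The new part is the decay estimate of Steps 1--3.

\medskip
\noindent\emph{Step 1. Two quadratic relations.}
If $u$ is $p$-harmonic, then $V$ satisfies a quadratic differential inequality with constant coefficients. The tensor $V\otimes V-\frac1p|V|^2\Id$ is also quadratic in $V$, and it is divergence free. Both facts are known. The first is a form of the inequality used in \cite{DPZZ20}, and the second is the conservation law behind the identity of Pohozaev~\cite{Poh65}.

\medskip
\noindent\emph{Step 2. A weighted inequality.}
We integrate the inequality against $|x|^{-1-2s}$ and add a multiple of the Pohozaev identity of the same homogeneity. Spherical harmonics and the Fourier transform in $\log|x|$ reduce the resulting quadratic form to $2\times2$ matrices. For a suitable multiplier, these are positive for all $0<s\le\frac p{2m}$. Weighted $L^2$-estimates of this kind originate with Cordes~\cite{Cor56}; see \cite{Kos95} for systems, \cite{CM08} for vector fields, and \cite{MW88} for the Cordes condition in the theory of the $p$-Laplacian. Our addition is the Pohozaev term, without which our form is not positive at $s=\frac p{2m}$.

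\medskip
\noindent\emph{Step 3. Decay at critical points.}
Starting from the classical H\"older estimate, we increase $s$ in finitely many steps to a value above $\frac p{2m}$. It follows that the gradient of a $p$-harmonic function vanishes to an order greater than $\frac1m$ at each critical point. Compactness turns this into a one-step improvement for solutions of \eqref{eq:main} with small source and small central gradient.

\medskip
\noindent\emph{Step 4. Iteration and stopping.}
We repeat the improvement while $|Du(0)|\le\varepsilon r_k^\beta$. If the iteration stops, the rescaled gradient lies in a fixed annulus near the origin, and linear estimates take over. The two regimes give the same pointwise expansion, from which both theorems follow.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the classical estimates and the two relations for $V$. Section~\ref{sec:weighted} proves the weighted inequality. Section~\ref{sec:onestep} derives the decay at critical points and the one-step improvement. Section~\ref{sec:iteration} contains the iteration and the analysis of the stopping scale. The theorems are proved in Section~\ref{sec:proof}.

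\subsection{Notations}
From now on $n=3$, $\frac43\le p\le4$ and $p\ne2$.
\begin{itemize}
\item $B_r(x)$ is the open ball of radius $r$ centered at $x$, and $B_r:=B_r(0)$.
\item For $x\ne0$ we write $\omega:=x/|x|$. The radial and tangential parts of a vector field $X$ are $X_r:=X\cdot\omega$ and $X_T:=X-X_r\omega$.
\item $(DX)_{ij}:=\partial_jX_i$, and $J(X):=\tr\bigl((DX)^2\bigr)-(\dv X)^2$. Thus
\begin{equation}\label{eq:DX}
 |DX|^2=(\dv X)^2+|\curl X|^2+J(X).
\end{equation}
\item $\nabla$ denotes the gradient on the unit sphere $\mathbb S^2$.
\item $C$ and $c$ are positive constants that may change from line to line. Decimal numbers in formulas are exact.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We first state the known regularity results that we use, and then compute the two relations satisfied by the natural gradient.

\subsection{Weak solutions}
A function $u\in W^{1,p}_{\mathrm{loc}}(B_1)$ is a weak solution of \eqref{eq:main} if
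\[
 \int|Du|^{p-2}Du\cdot D\varphi\,dx=\int f\varphi\,dx\quad\text{for all }\varphi\in C_c^\infty(B_1).
\]
It is $p$-harmonic if $f=0$. The next lemma is classical. See \cite{Uhl77,DiB83,Lew83,Tol84}, and \cite{BI87,AF89} for the Sobolev regularity of $V$.

\begin{lemma}\label{lem:classical}
Let $u$ be a bounded weak solution of \eqref{eq:main}.
\begin{enumerate}[label=\rm(\roman*)]
\item There exists $\alpha_0=\alpha_0(p)\in(0,1)$ such that, for every $r<1$,
\[
 \|Du\|_{C^{0,\alpha_0}(B_r)}\le C(p,r)\Bigl(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Bigr).
\]
\item If $f=0$, then $u$ is smooth in $\{Du\ne0\}$, the field $V$ in \eqref{eq:V} belongs to $W^{1,2}_{\mathrm{loc}}(B_1)$, and
\[
 \sup_{B_r}|Du|^p\le\frac{C(p)}{r^3}\int_{B_{2r}}|Du|^p\,dx,\qquad0<r\le\tfrac14 .
\]
\end{enumerate}
\end{lemma}

\subsection{The natural gradient}
Set
\begin{equation}\label{eq:theta}
 \theta:=\frac{p-2}p,\qquad s_p:=\frac1{1+|\theta|}=\frac p{2m}.
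\end{equation}
Our assumption on $p$ means that $0<|\theta|\le\frac12$. We also put
\[
 a:=\frac{(p-2)^2}{2(p^2-1)}=\frac{2\theta^2}{(1+\theta)(3-\theta)},\qquad
 b:=\frac{(p-2)^2}{4p}=\frac{\theta^2}{2(1-\theta)} .
\]
Both numbers lie in $(0,1)$.

\begin{lemma}\label{lem:pointwise}
If $u$ is $p$-harmonic, then almost everywhere
\begin{gather}
 \frac1a(\dv V)^2+\frac1b|\curl V|^2\le J(V),\label{eq:cordes}\\
 \dv\Bigl(V\otimes V-\frac1p|V|^2\Id\Bigr)=0.\label{eq:stress}
\end{gather}
\end{lemma}

\begin{proof}
Since $DV=0$ almost everywhere on $\{V=0\}$, it suffices to consider a point where $Du\ne0$. Rotate the coordinates so that $Du=|Du|e_3$ there, and write
\[
 |Du|^{\frac{p-2}2}D^2u=\begin{pmatrix}S&\kappa\\ \kappa^T&z\end{pmatrix},
 \qquad\text{so that}\qquad
 DV=\begin{pmatrix}S&\kappa\\ \frac p2\kappa^T&\frac p2z\end{pmatrix}.
\]
Here $S$ is a symmetric $2\times2$ matrix, $\kappa\in\R^2$ and $z\in\R$. The equation reads $\tr S=-(p-1)z$. Hence
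\[
 \dv V=-\frac{p-2}2\,z,\qquad|\curl V|=\frac{|p-2|}2\,|\kappa| .
\]
Using $|S|^2\ge\frac12(\tr S)^2$, we find
\[
 J(V)=|S|^2+p|\kappa|^2+(p-1)z^2\ge\frac{p^2-1}2\,z^2+p|\kappa|^2,
\]
which is \eqref{eq:cordes}. Moreover,
\[
 \dv(V\otimes V)=V\dv V+DV\,V=|V|(\kappa,z)=\frac1pD|V|^2 .\qedhere
\]
\end{proof}

\section{A weighted inequality for vector fields}\label{sec:weighted}

This section does not involve the equation. Fix the multiplier
\[
 \mu:=\frac{24}{5\theta}.
\]
For $s>0$ and a field $X\in W^{1,2}(\R^3;\R^3)$ with compact support in $\R^3\setminus\{0\}$, define
\begin{equation}\label{eq:Q}
\begin{aligned}
 \mathcal Q_s(X):={}&\int\Bigl(\frac1a(\dv X)^2+\frac1b|\curl X|^2-J(X)\Bigr)\frac{dx}{|x|^{1+2s}}\\
 &+\mu s\int\Bigl((2+s+\theta s)X_r^2-(1+s-\theta s)|X_T|^2\Bigr)\frac{dx}{|x|^{3+2s}} .
\end{aligned}
\end{equation}
The first integral corresponds to \eqref{eq:cordes}. The second corresponds to \eqref{eq:stress}, because
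\begin{equation}\label{eq:testfield}
 D\bigl(|x|^{-3-2s}x\bigr)=|x|^{-3-2s}\bigl(\Id-(3+2s)\,\omega\otimes\omega\bigr)
\end{equation}
and $\frac2p=1-\theta$ give
\begin{equation}\label{eq:contraction}
 \Bigl(X\otimes X-\frac{|X|^2}p\Id\Bigr):D\frac{x}{|x|^{3+2s}}
 =\frac{(1+s-\theta s)|X_T|^2-(2+s+\theta s)X_r^2}{|x|^{3+2s}} .
\end{equation}
Our goal is to show that $\mathcal Q_s$ is coercive for all $s$ up to a value larger than $s_p$.

\subsection{Separation of variables}
Put $A:=a\mu$ and $B:=b\mu$, and define
\begin{align*}
 P&:=(s+2)^2+2a(1+2s)+As(2+s+\theta s),\\
 R&:=(s+1)^2+b(1+2s)-Bs(1+s-\theta s),\\
 L&:=2(s+1)(s+2)+a(1+b)(1+2s)^2+2b(1+2s)(s+1)\\
 &\qquad+As(1+s-\theta s)-Bs(2+s+\theta s),\\
 \mathcal D(\lambda)&:=\lambda^2-L\lambda+PR .
\end{align*}

\begin{lemma}[Reduction to the first two modes]\label{lem:symbol}
Let $I\subset(0,\infty)$ be a compact interval such that
\begin{equation}\label{eq:conditions}
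 P>0,\quad R>0,\quad PR<72,\quad\mathcal D(2)>0,\quad\mathcal D(6)>0
\end{equation}
for every $s\in I$. Then there exists $c=c(p,I)>0$ such that, for all $s\in I$ and all $X$ as above,
\begin{equation}\label{eq:coercive}
 \mathcal Q_s(X)\ge c\int\bigl(|X|^2+|x|^2|DX|^2\bigr)\frac{dx}{|x|^{3+2s}} .
\end{equation}
\end{lemma}

\begin{proof}
By density we may assume that $X$ is smooth.

\smallskip
\noindent\emph{Step 1: the null Lagrangian.}
Since $J(X)=\dv(DX\,X-X\dv X)$,
\begin{equation}\label{eq:J1}
 \int\frac{J(X)}{|x|^{1+2s}}\,dx=(1+2s)\int\frac{x\cdot(DX\,X-X\dv X)}{|x|^{3+2s}}\,dx .
\end{equation}
Write $DX\,X=\dv(X\otimes X)-X\dv X$ and integrate by parts again. By \eqref{eq:testfield},
\begin{equation}\label{eq:J2}
 \int\frac{J(X)}{|x|^{1+2s}}\,dx=(1+2s)\int\frac{(2+2s)X_r^2-|X_T|^2-2|x|X_r\dv X}{|x|^{3+2s}}\,dx .
\end{equation}

\smallskip
\noindent\emph{Step 2: spherical harmonics.}
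Let $Y$ run through a real orthonormal basis of spherical harmonics, with eigenvalues $\lambda\in\{0,2,6,12,\dots\}$. The fields
\[
 E_1:=Y\omega,\qquad E_2:=\lambda^{-\frac12}\nabla Y,\qquad E_3:=\omega\times E_2
\]
form an orthonormal basis of $L^2(\mathbb S^2;\R^3)$, where $E_2$ and $E_3$ are omitted for $\lambda=0$. With $t:=\log|x|$, expand
\[
 X=|x|^s\sum_Y\bigl(v_1(t)E_1+v_2(t)E_2+v_3(t)E_3\bigr).
\]
The coefficients depend on $Y$, and
\[
 \int|X|^2|x|^{-3-2s}\,dx=\sum_Y\int_\R(v_1^2+v_2^2+v_3^2)\,dt .
\]
In polar coordinates,
\begin{align*}
 \dv X&=|x|^{s-1}\sum_Y\bigl(v_1'+(s+2)v_1-\sqrt\lambda\,v_2\bigr)Y,\\
 \curl X&=|x|^{s-1}\sum_Y\Bigl[\bigl(v_2'+(s+1)v_2-\sqrt\lambda\,v_1\bigr)E_3\\
 &\hspace{30mm}-\bigl(v_3'+(s+1)v_3\bigr)E_2-\sqrt\lambda\,v_3E_1\Bigr].
\end{align*}
In particular, the right-hand side of \eqref{eq:J2} equals
\[
 (1+2s)\sum_Y\int_\R\bigl(2\sqrt\lambda\,v_1v_2-2v_1^2-v_2^2-v_3^2\bigr)\,dt .
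\]
Thus different $Y$ do not interact in $\mathcal Q_s$. Take the Fourier transform in $t$, with dual variable $\tau$. By Plancherel's theorem, the contribution of $Y$ is the integral over $\tau$ of a Hermitian form in $(\hat v_1,\hat v_2,\hat v_3)$. Its nonzero entries are
\begin{gather*}
 H_{11}=\frac{P+\tau^2}a+\frac\lambda b,\qquad
 H_{22}=\frac{R+\tau^2}b+\frac\lambda a,\qquad
 H_{33}=\frac{R+\tau^2+\lambda}b,\\
 H_{12}=\overline{H_{21}}=-\sqrt\lambda\,\Bigl(\frac{s+2+i\tau}a+\frac{s+1-i\tau}b+1+2s\Bigr).
\end{gather*}

\smallskip
\noindent\emph{Step 3: positivity.}
The diagonal entries have a positive lower bound because $P,R>0$. This takes care of $\lambda=0$ and of $\hat v_3$. For the remaining block, multiplying out gives
\[
 ab\bigl(H_{11}H_{22}-|H_{12}|^2\bigr)=\mathcal D(\lambda)+(P+R+2\lambda)\tau^2+\tau^4 .
\]
For $\lambda\ge12$,
\[
 \frac{\mathcal D(\lambda)}\lambda=\frac{\mathcal D(6)}6+(\lambda-6)\Bigl(1-\frac{PR}{6\lambda}\Bigr)
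 \ge\frac\lambda2\Bigl(1-\frac{PR}{72}\Bigr).
\]
Hence \eqref{eq:conditions} implies $\mathcal D(\lambda)\ge c\lambda^2$ for every nonzero eigenvalue $\lambda$, uniformly in $s\in I$. The block therefore has determinant at least $c(\lambda+\tau^2)^2$, and its trace is positive and at most $C(\lambda+\tau^2)$. Its eigenvalues have a positive lower bound, and so
\begin{equation}\label{eq:L2}
 \mathcal Q_s(X)\ge c\int|X|^2|x|^{-3-2s}\,dx .
\end{equation}

Finally, \eqref{eq:DX} and $a,b<1$ show that the first bracket in \eqref{eq:Q} is at least $|DX|^2-2J(X)$. By \eqref{eq:J1} and Young's inequality,
\[
 \mathcal Q_s(X)\ge\frac12\int|DX|^2|x|^{-1-2s}\,dx-C\int|X|^2|x|^{-3-2s}\,dx .
\]
Adding a large multiple of \eqref{eq:L2} proves \eqref{eq:coercive}.
\end{proof}

\subsection{Verification of the five inequalities}

\begin{lemma}\label{lem:algebra}
If $0<|\theta|\le\frac12$ and $0<s\le s_p$, then \eqref{eq:conditions} holds.
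\end{lemma}

\begin{proof}
\emph{Step 1: bounds for $P$ and $R$.}
We have $s<1$ and $0<s\pm\theta s\le1$. The functions
\[
 A=\frac{9.6\,\theta}{(1+\theta)(3-\theta)},\qquad B=\frac{2.4\,\theta}{1-\theta}
\]
are increasing in $\theta$, and $a=\frac5{24}\theta A$, $b=\frac5{24}\theta B$.

If $\theta>0$, then $0<A\le1.28$, $0<B\le2.4$, $(1-\theta)B\le1.2$, $a\le\frac2{15}$ and $b\le\frac14$. Hence
\[
 0<P<14,\qquad 0<(s+1)^2-2.4s-1.2s^2\le R<5 .
\]
If $\theta<0$, then $-3<A<0$, $-0.8\le B<0$, $a\le\frac27$ and $b\le\frac1{12}$. Hence
\[
 0<(s+2)^2-9s\le P<11,\qquad0<R<6 .
\]
In both cases $PR<72$.

\smallskip
\noindent\emph{Step 2: expansion in $s$.}
Since $aB=bA$, the constant and linear terms of $\mathcal D(2)=4-2L+PR$ cancel. We obtain $\mathcal D(2)=s^2(d_0+d_1s+d_2s^2)$, where
\begin{align*}
 d_0&=9+2a+b+3(1+\theta)A-6(1-\theta)B+(3\theta-1)aB-2AB,\\
 d_1&=6+4a+2b+(4+2\theta)A-(5-4\theta)B+2(3\theta-1)aB-(3-\theta)AB,\\
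 d_2&=\bigl(1+(1+\theta)A\bigr)\bigl(1-(1-\theta)B\bigr).
\end{align*}
Also $\mathcal D(6)=\mathcal D(2)+32-4L$. To clear denominators, let $\Gamma:=(1-\theta^2)(3-\theta)>0$. Then
\[
 \Gamma a=2\theta^2(1-\theta),\qquad\Gamma b=\tfrac12\theta^2(1+\theta)(3-\theta),\qquad\Gamma ab=\theta^4 .
\]
Substitution yields
\begin{align*}
 \Gamma\mathcal D(2)&=s^2(g_0+g_1s+g_2s^2),\\
 \Gamma\mathcal D(6)&=h_0+h_1s+h_2s^2+g_1s^3+g_2s^4,
\end{align*}
with
\begin{align*}
 g_0&=27-23.4\theta-53.18\theta^2+15.6\theta^3-0.5\theta^4,\\
 g_1&=18-3.6\theta-90.52\theta^2+25.44\theta^3+18.2\theta^4,\\
 g_2&=(1-\theta^2)(3+1.4\theta-20.64\theta^2),\\
 h_0&=48-16\theta-68\theta^2+16\theta^3,\\
 h_1&=-72+43.2\theta+80.8\theta^2-35.2\theta^3-4\theta^4,\\
 h_2&=3-25\theta+39.62\theta^2-5.2\theta^3-18.1\theta^4 .
\end{align*}

\smallskip
\noindent\emph{Step 3: the mode $\lambda=2$.}
The polynomials $g_0$, $g_1$ and $3+1.4\theta-20.64\theta^2$ are concave on $[-\frac12,\frac12]$. Evaluating them at $\theta=0$ and $\theta=\pm\frac12$, we get
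\begin{alignat*}{4}
 g_0&>3.9,&\qquad g_1&>-2.2,&\qquad g_2&>-1.5&\qquad&\text{if }\theta>0,\\
 g_0&>23,&g_1&>-5,&g_2&>-3&&\text{if }\theta<0 .
\end{alignat*}
As $0<s<1$, it follows that $\mathcal D(2)>0$.

\smallskip
\noindent\emph{Step 4: the mode $\lambda=6$ at $s=s_p$.}
Put $y:=|\theta|$. For $s=\frac1{1+y}$, the formulas of Step 2 give
\[
 \frac{(1+y)^3}{y^2}\,\Gamma\mathcal D(6)=
 \begin{cases}
 25.26+62.1y-170.7y^2-81.3y^3+12y^4,&\theta>0,\\
 1.26+69.62y-83.5y^2-106.9y^3-20y^4,&\theta<0 .
 \end{cases}
\]
Both polynomials are concave on $[0,\frac12]$ and positive at $y=0$. Their values at $y=\frac12$ are $4.2225$ and $0.5825$. Thus $\mathcal D(6)>0$ at $s=s_p$.

\smallskip
\noindent\emph{Step 5: the mode $\lambda=6$ for $s<s_p$.}
It remains to show that $\phi(s):=s^{-2}\Gamma\mathcal D(6)$ decreases on $(0,s_p]$. We have
\[
 -s^2\phi'(s)=\frac{2h_0}s+h_1-g_1s^2-2g_2s^3 .
\]
Here $h_0>0$. With $\theta^+:=\max\{\theta,0\}$,
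\begin{align*}
 g_1-6\Gamma&=2.4\theta-\theta^2(72.52-19.44\theta-18.2\theta^2)\le2.4\theta^+,\\
 g_2-\Gamma&=(1-\theta^2)(2.4\theta-20.64\theta^2)\le2.4\theta^+ .
\end{align*}
Consequently,
\begin{align*}
 -s^2\phi'(s)&\ge2(1+y)h_0+h_1-8\Gamma-7.2\theta^+\\
 &=\begin{cases}
 y\,(108-63.2y-147.2y^2+28y^3),&\theta>0,\\
 y\,(76.8+0.8y-124.8y^2-36y^3),&\theta<0 .
 \end{cases}
\end{align*}
For $0<y\le\frac12$, both brackets exceed $39$. This completes the proof.
\end{proof}

The inequalities \eqref{eq:conditions} are strict and continuous in $s$, so they persist slightly beyond $s_p$. The two lemmas therefore give the following statement.

\begin{proposition}[Weighted inequality]\label{prop:weighted}
There exists $\bar s=\bar s(p)\in(s_p,1)$ with the following property. For every $s_0\in(0,\bar s)$, inequality \eqref{eq:coercive} holds for all $s\in[s_0,\bar s]$ with a constant $c=c(p,s_0)>0$.
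\end{proposition}

\section{Decay at critical points and one-step improvement}\label{sec:onestep}

We now apply the weighted inequality to the natural gradient. Set
\[
 \bar\alpha:=\frac{2\bar s}p .
\]
By \eqref{eq:theta} and $\bar s>s_p$, we have $\bar\alpha>\frac1m$.

\begin{proposition}[Decay at a critical point]\label{prop:decay}
Let $u$ be $p$-harmonic in $B_1$, with $|Du|\le1$ and $Du(0)=0$. Then
\[
 \sup_{B_r}|Du|\le C_0r^{\bar\alpha},\qquad0<r\le\tfrac14,
\]
where $C_0$ depends only on $p$.
\end{proposition}

\begin{proof}
We may assume that $u(0)=0$. Let $s_0:=\min\{\frac{p\alpha_0}4,\frac{\bar s}2\}$.

\smallskip
\noindent\emph{Step 1: localization.}
We claim that there exists $C_1=C_1(p)$ such that
\begin{equation}\label{eq:local}
 \int\eta^2|V|^2\frac{dx}{|x|^{3+2s}}\le C_1\int|x|^2|D\eta|^2|V|^2\frac{dx}{|x|^{3+2s}}
\end{equation}
for all $s\in[s_0,\bar s]$ and all Lipschitz $\eta$ with compact support in $B_1\setminus\{0\}$.

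Take $X:=\eta V$. Then $\eta DV=DX-V\otimes D\eta$, and \eqref{eq:cordes} gives
\[
 \frac1a(\dv X)^2+\frac1b|\curl X|^2-J(X)\le C\bigl(|DX|+|V||D\eta|\bigr)|V||D\eta| .
\]
The tensor in \eqref{eq:stress} belongs to $W^{1,2}_{\mathrm{loc}}$, so we may test that identity with $\eta^2|x|^{-3-2s}x$. By \eqref{eq:contraction}, the second integral in \eqref{eq:Q} has absolute value at most
\[
 C\int|X||V||D\eta|\,|x|^{-2-2s}\,dx .
\]
Let $N^2$ be the integral in \eqref{eq:coercive}, and let $E^2$ be the integral on the right of \eqref{eq:local}. Proposition~\ref{prop:weighted} and the Cauchy--Schwarz inequality give
\[
 cN^2\le\mathcal Q_s(X)\le C(N+E)E .
\]
Hence $N\le CE$, which proves \eqref{eq:local}.

\smallskip
\noindent\emph{Step 2: increasing the weight.}
Fix a nonnegative $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ in $B_{1/2}$, and put
\[
 \mathcal I(s):=\int\zeta^2|V|^2|x|^{-3-2s}\,dx .
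\]
Lemma~\ref{lem:classical}(i) gives $|V|^2=|Du|^p\le C|x|^{p\alpha_0}$, so $\mathcal I(s_0)<\infty$. Choose an integer $j=j(p)\ge1$ such that $\delta:=(\bar s-s_0)/j$ satisfies $4C_1\delta^2\le1$.

Suppose that $s\in[s_0,\bar s]$ and $\mathcal I(s)<\infty$. Then \eqref{eq:local} also holds for Lipschitz $\eta$ with compact support in $B_1$. Indeed, multiply $\eta$ by a cutoff that vanishes in $B_r$, equals $1$ outside $B_{2r}$, and has gradient at most $\frac1r$. The additional terms on the right are bounded by $C(\eta)\int_{B_{2r}}|V|^2|x|^{-3-2s}\,dx$, which tends to zero with $r$.

For $\epsilon>0$, take $\eta:=\zeta\,(|x|+\epsilon)^{-\delta}$. Since
\[
 |x|^2|D\eta|^2\le2\delta^2\eta^2+2|D\zeta|^2,
\]
the term containing $\eta^2$, which is finite, can be absorbed on the left of \eqref{eq:local}. Letting $\epsilon\to0$, we obtain
\[
 \mathcal I(s+\delta)\le4C_1\int|D\zeta|^2|V|^2|x|^{-3-2s}\,dx\le C(p).
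\]
After $j$ steps, $\mathcal I(\bar s)\le C(p)$. Therefore $\int_{B_{2r}}|Du|^p\,dx\le Cr^{3+2\bar s}$ for $r\le\frac14$, and Lemma~\ref{lem:classical}(ii) gives the assertion.
\end{proof}

\begin{lemma}[One-step improvement]\label{lem:onestep}
Let $0<\beta<\bar\alpha$. There exist $\rho\in(0,\frac14)$ and $\varepsilon\in(0,1)$, depending only on $p$ and $\beta$, with the following property. If $u$ is a weak solution of \eqref{eq:main} and
\[
 \|Du\|_{L^\infty(B_1)}\le1,\qquad|Du(0)|\le\varepsilon,\qquad\|f\|_{L^\infty(B_1)}\le\varepsilon,
\]
then $\sup_{B_\rho}|Du|\le\rho^\beta$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that $C_0\rho^{\bar\alpha}\le\frac12\rho^\beta$. If no $\varepsilon$ works, there are solutions $u_j$ with sources $f_j$ such that
\[
 u_j(0)=0,\quad|Du_j|\le1,\quad|Du_j(0)|+\|f_j\|_\infty\to0,\quad\sup_{B_\rho}|Du_j|>\rho^\beta .
\]
By Lemma~\ref{lem:classical}(i), a subsequence converges in $C^1_{\mathrm{loc}}(B_1)$. The limit $u_\infty$ is $p$-harmonic and satisfies $|Du_\infty|\le1$, $Du_\infty(0)=0$ and $\sup_{B_\rho}|Du_\infty|\ge\rho^\beta$. This contradicts Proposition~\ref{prop:decay}.
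\end{proof}

\section{The critical iteration and the stopping scale}\label{sec:iteration}

Fix $\beta\in(0,\bar\alpha)$, and let $\rho$ and $\varepsilon$ be given by Lemma~\ref{lem:onestep}. In this section $u$ is a weak solution of \eqref{eq:main} such that
\begin{equation}\label{eq:normalized}
 u(0)=0,\qquad\|Du\|_{L^\infty(B_1)}\le1,\qquad\|f\|_{L^\infty(B_1)}\le\varepsilon .
\end{equation}
We also assume that
\begin{equation}\label{eq:scaling}
 f=0\qquad\text{or}\qquad\beta(p-1)\le1 .
\end{equation}
For $r_k:=\rho^k$, define
\[
 u_k(x):=\frac{u(r_kx)}{r_k^{1+\beta}},\qquad f_k(x):=r_k^{1-\beta(p-1)}f(r_kx).
\]
Then $-\Delta_pu_k=f_k$ in $B_1$, and $\|f_k\|_\infty\le\varepsilon$ by \eqref{eq:scaling}.

\subsection{The critical levels}
Call the level $k\ge0$ \emph{critical} if $|Du(0)|\le\varepsilon r_k^\beta$. Let $k_*$ be the first level that is not critical, and set $r_*:=r_{k_*}$. If every level is critical, set $k_*:=\infty$ and $r_*:=0$.

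\begin{proposition}[Critical iteration]\label{prop:iteration}
We have $|Du_k|\le1$ in $B_1$ for every finite $k\le k_*$. Consequently,
\begin{equation}\label{eq:growth}
 |Du(x)|\le\rho^{-\beta}\max\{|x|,r_*\}^\beta,\qquad x\in B_1 .
\end{equation}
\end{proposition}

\begin{proof}
The case $k=0$ is \eqref{eq:normalized}. Suppose that the bound holds at a level $k<k_*$. Then $|Du_k(0)|\le\varepsilon$, and Lemma~\ref{lem:onestep} gives $|Du_k|\le\rho^\beta$ in $B_\rho$. This is the bound at level $k+1$.

Thus $|Du|\le r_k^\beta$ in $B_{r_k}$ for all finite $k\le k_*$. This gives \eqref{eq:growth} if $x=0$ or $|x|<r_*$. For the remaining $x$, use the level $k<k_*$ with $r_{k+1}\le|x|<r_k$.
\end{proof}

\subsection{Uniformly elliptic estimates at the stopping scale}

\begin{lemma}\label{lem:stopping}
Suppose that $k_*<\infty$, and let $w:=u_{k_*}$. There exists $\sigma=\sigma(p,\beta)\in(0,\frac14)$ such that $\frac\varepsilon2\le|Dw|\le1$ in $B_\sigma$ and
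\[
 \|Dw\|_{C^{0,\alpha}(B_\sigma)}\le C(p,\beta,\alpha)\qquad\text{for every }\alpha\in(0,1).
\]
If $f=0$, then also $\|Dw\|_{C^2(B_\sigma)}\le C(p,\beta)$.
\end{lemma}

\begin{proof}
We know that $w(0)=0$, $|Dw|\le1$ in $B_1$, and $|Dw(0)|>\varepsilon$. By Lemma~\ref{lem:classical}(i), we can choose $\sigma$ so that $|Dw-Dw(0)|\le\frac\varepsilon2$ in $B_{2\sigma}$. On this ball, $Dw$ takes values in a convex set at distance at least $\frac\varepsilon2$ from the origin.

For a unit vector $e$ and small $h>0$, let $w^h(x):=\frac{w(x+he)-w(x)}h$. Then $|w^h|\le1$ and
\[
 -\dv(\mathrm A^hDw^h)=\dv\Bigl(e\int_0^1f_{k_*}(x+the)\,dt\Bigr)\quad\text{in }B_{3\sigma/2}.
\]
Here $\mathrm A^h(x)$ is the average of the derivative of $\xi\mapsto|\xi|^{p-2}\xi$ over the segment from $Dw(x)$ to $Dw(x+he)$. These matrices are uniformly elliptic and bounded in $C^{0,\alpha_0}$, independently of $h$. The interior $L^q$-estimate \cite[Chapter~7]{GM12} bounds $Dw^h$ in $L^q(B_\sigma)$ for every $q<\infty$. Letting $h\to0$ and applying Morrey's embedding proves the H\"older bound. If $f=0$, repeated use of the Schauder estimates \cite[Chapter~5]{GM12} bounds all derivatives of $w$ in $B_\sigma$.
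\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:homogeneous}}\label{sec:proof}

We first merge the two regimes into an expansion at the origin whose constants do not depend on $k_*$. We then move the center and remove the normalization. A similar passage from decay at critical points to higher-order expansions is used in the plane in \cite{MSTU26}.

\subsection{A common expansion}

\begin{proposition}\label{prop:expansion}
Let $0<\beta<\bar\alpha$, and let $u$ be a weak solution of \eqref{eq:main} satisfying \eqref{eq:normalized} and \eqref{eq:scaling}. The following statements hold with $C=C(p,\beta)$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\beta<1$, then $|Du(x)-Du(0)|\le C|x|^\beta$ in $B_1$.
\item Suppose that $f=0$ and $m\beta=1+\gamma$ with $0<\gamma<1$. Set $G:=|Du|^{m-1}Du$. Then there is a matrix $\mathrm M$ with $|\mathrm M|\le C$ such that
\[
 |G(x)-G(0)-\mathrm Mx|\le C|x|^{1+\gamma}\quad\text{in }B_1 .
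\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $k_*=\infty$, then both statements follow from \eqref{eq:growth}, with $Du(0)=0$ and $\mathrm M=0$. Assume that $k_*<\infty$, and let $w$ and $\sigma$ be as in Lemma~\ref{lem:stopping}.

For (i), note that $Du(x)=r_*^\beta Dw(x/r_*)$. If $|x|<\sigma r_*$, the estimate follows from Lemma~\ref{lem:stopping} with $\alpha=\beta$. If $|x|\ge\sigma r_*$, then \eqref{eq:growth} bounds both $|Du(x)|$ and $|Du(0)|$ by $C|x|^\beta$.

For (ii), let $G_*:=|Dw|^{m-1}Dw$, so that $G(x)=r_*^{1+\gamma}G_*(x/r_*)$. Lemma~\ref{lem:stopping} gives $\|G_*\|_{C^2(B_\sigma)}\le C$. Put $\mathrm M:=r_*^\gamma DG_*(0)$. If $|x|<\sigma r_*$, Taylor's formula yields
\[
 |G(x)-G(0)-\mathrm Mx|\le Cr_*^{\gamma-1}|x|^2\le C|x|^{1+\gamma}.
\]
If $|x|\ge\sigma r_*$, then \eqref{eq:growth} and $|\mathrm M|\le Cr_*^\gamma$ bound each of the three terms by $C|x|^{1+\gamma}$.
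\end{proof}

\subsection{Normalization and conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both cases of the theorem, $\beta<1$, $\beta\le\frac1m<\bar\alpha$ and $\beta(p-1)\le1$. Let
\[
 U:=\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}},
\]
which we may assume to be positive. By Lemma~\ref{lem:classical}(i), there exists $K=K(p,\beta)$ such that $|Du|\le KU$ in $B_{3/4}$ and $K^{1-p}\le\varepsilon$. For $x_0\in B_{1/2}$, define
\begin{equation}\label{eq:v}
 v(x):=\frac4{KU}\Bigl(u\bigl(x_0+\tfrac x4\bigr)-u(x_0)\Bigr).
\end{equation}
Then $|Dv|\le1$ in $B_1$ and
\[
 -\Delta_pv=\frac{f(x_0+\frac x4)}{4(KU)^{p-1}},
\]
so $v$ satisfies \eqref{eq:normalized}. Proposition~\ref{prop:expansion}(i) gives
\[
 |Du(x)-Du(x_0)|\le CU|x-x_0|^\beta\qquad\text{for }|x-x_0|<\tfrac14 .
\]
For points of $B_{1/2}$ at a larger distance, we use $|Du|\le KU$. This proves the theorem.
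\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous}]
Since $m\bar\alpha>1$, we can fix $\gamma=\gamma(p)\in(0,1)$ such that $\beta:=\frac{1+\gamma}m<\bar\alpha$. Let $G:=|Du|^{m-1}Du$. Apply Proposition~\ref{prop:expansion}(ii) to the function \eqref{eq:v}, with $f=0$ and this $\beta$. For every $x_0\in B_{1/2}$, we obtain a matrix $\mathrm M(x_0)$ such that $|\mathrm M(x_0)|\le CU^m$ and
\[
 |G(x)-G(x_0)-\mathrm M(x_0)(x-x_0)|\le CU^m|x-x_0|^{1+\gamma}\qquad\text{for }|x-x_0|<\tfrac14 .
\]
Thus $G$ is differentiable in $B_{1/2}$, with $DG=\mathrm M$.

Let $x_0,x_1\in B_{1/2}$ with $0<d:=|x_0-x_1|<\frac18$. On $B_d(x_0)$, the affine approximations at $x_0$ and $x_1$ both differ from $G$ by at most $CU^md^{1+\gamma}$. Their linear parts therefore satisfy
\[
 |DG(x_0)-DG(x_1)|\le CU^md^\gamma .
\]
For $d\ge\frac18$, the same inequality follows from the bound for $\mathrm M$. Together with $|G|\le(KU)^m$, this is the asserted estimate.
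\end{proof}

\end{document}
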